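# Bochner–Riesz means for Schur multipliers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Carleson–Sjölin theorem to Schur multipliers, assuming neither translation invariance nor curvature. If $\rho$ is a smooth defining function of a domain in the product of two surfaces, then $\rho_+^\delta$ is locally a Schur multiplier of the Schatten–von Neumann class $\boldsymbol S_p$ for all $\delta>0$ and $4/3\le p\le4$. We obtain the sharp range of $\delta$ for all $p$ in dimension two, and for $p\ge4$ in every dimension. We also consider Sobolev functions of $\rho$, logarithmic estimates, and domains of finite smoothness.

### Moyennes de Bochner–Riesz pour les multiplicateurs de Schur

**Résumé.** Nous étendons le théorème de Carleson–Sjölin aux multiplicateurs de Schur, sans hypothèse d'invariance par translation ni de courbure. Les exposants obtenus sont optimaux pour tout $p$ en dimension deux, et pour $p\ge4$ en toute dimension.

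### Version française abrégée

La fonction indicatrice d'un domaine lisse à bord courbe n'est pas un multiplicateur de Schur de $\boldsymbol S_p$ si $p\ne2$ (voir [PST]). Nous montrons que, sur le produit de deux surfaces, une régularisation arbitrairement faible suffit :

*Soit $\rho$ une fonction réelle lisse dont la différentielle ne s'annule pas sur $\{\rho=0\}$. Alors $\rho_+^\delta$ est localement un multiplicateur de Schur de $\boldsymbol S_p$ pour $\delta>0$ et $4/3\le p\le4$.*

La preuve ramène la norme dans $\boldsymbol S_4$ à celles de sous-matrices associées à des rectangles curvilignes. Les autres résultats figurent dans la version anglaise.

---

## 1. Introduction

This note is concerned with Schur multipliers whose symbols are singular along a hypersurface. For a function $\Phi$ on a product of sets $X\times Y$ and $1\le p\le\infty$, let $\|\Phi\|_{\mathfrak M_p}$ be the least constant $C$ such that
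$$
\big\|\{\Phi(x_i,y_j)A_{ij}\}\big\|_{\boldsymbol S_p}\le C\|A\|_{\boldsymbol S_p}
$$
for all finite matrices $A$ and all points $x_i\in X$, $y_j\in Y$. We write $\Phi\in\mathfrak M_p(X\times Y)$ if it is finite. Points may be repeated, so this is a completely bounded norm. For continuous $\Phi$ it also controls the multiplication of kernels of integral operators by $\Phi$, see [LS, Theorem 1.19]. Throughout,
$$
a=\Big|\frac1p-\frac12\Big|,\qquad u_+=\max\{u,0\}.
$$

Recall that the characteristic function of the disc is not a Fourier multiplier of $L^p(\mathbb R^2)$ for $p\ne2$ [F]. On the other hand, it was proved in [CS] that for $\delta>0$ the function $(1-|\xi|^2)_+^\delta$ is a multiplier if and only if $\delta>2a-\frac12$. Later the sufficiency was extended to arbitrary smooth curves in [Sj], and a logarithmic estimate for thin annuli was found in [Co]. Radial multipliers of Sobolev class were treated in [Ca] and [CGT].

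Completely bounded Fourier multipliers correspond to Toeplitz symbols $\Phi(x,y)=m(x-y)$, see [NR] and [CdS]. The operator-valued Carleson–Sjölin theorem for the disc was proved in [L], which solved the two-dimensional case of a problem of [CXY].

Less is known for symbols that are not Toeplitz. The negative part of the theory was obtained in [PST]: near a transverse boundary point, the characteristic function of a $C^1$ domain is a multiplier of $\boldsymbol S_p$, $1<p\ne2<\infty$, only if it is a triangular truncation. Parcet [Pa] called for a non-Toeplitz Bochner–Riesz theorem in dimension two, with the symbols $\langle x,y\rangle_+^\delta$ on $S^2\times S^2$ as the motivating example. Multipliers on $\mathrm{SL}_3(\mathbb R)$ that are bounded exactly for $4/3\le p\le4$ were constructed recently in [SL3].

The proof in [L] uses the Fourier transform and a noncommutative Kakeya maximal function. For a general hypersurface there is no group to which it could be applied. The classical smoothness test of [BS1] gives only $\delta>a$ in dimension two. We use a different argument and obtain the following result.

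**Theorem 1.1.** *Let $M$ and $N$ be smooth manifolds of dimension $d\ge2$. Let $\rho$ be a real $C^\infty$ function on $M\times N$ whose differential does not vanish on $\{\rho=0\}$. Suppose that $1\le p\le\infty$ and*
$$
\delta>\delta_d(p)\overset{\rm def}=\max\Big\{da-\frac12,\ (d-2)a\Big\}.
$$
*Then $\rho_+^\delta\in\mathfrak M_p(X\times Y)$ for all compact sets $X\subset M$ and $Y\subset N$.*

For $d=2$ this is the full Carleson–Sjölin range, for every smooth domain. It covers $(\langle x,y\rangle-c)_+^\delta$ on $S^2$, $|c|<1$. It also covers $(r^2-\operatorname{dist}(x,y)^2)_+^\delta$ on any closed Riemannian surface, with $r$ below the injectivity radius. For $d\ge3$ the range is sharp when $a\ge1/4$. We do not reach the expected range when $d\ge3$ and $0<a<1/4$.

The proof expands the fourth power of the $\boldsymbol S_4$ norm as a sum over quadrilaterals, as is done for lacunary sets of matrix entries in [H]. We group the quadrilaterals by curvilinear rectangles, of the kind used in [W]. The resulting sum resembles the wave envelope sums of [GWZ]. On each rectangle the symbol is smooth and is estimated by Fourier expansion. Such a piecewise estimate of a Schur multiplier was used for dyadic cubes in [NP].

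In §2 we prove the basic inequality. In §3 we apply it to symbols $F\circ\rho$, with no regularity in the second variable. Theorem 1.1 and a logarithmic refinement are obtained in §4, and §5 is devoted to sharpness.

## 2. An estimate in $\boldsymbol S_4$

We use the following standard facts without comment. The norm in $\mathfrak M_p$ does not increase under substitutions $\Phi(\varphi_1(x),\varphi_2(y))$. It is unchanged if we transpose the variables or replace $p$ by $p'$. Its logarithm is convex in $1/p$, and $\|\Phi\|_{\mathfrak M_2}=\sup|\Phi|$.

Write points of $\mathbb R^d$ as $x=(t,z,w)$, where $t,z\in\mathbb R$ and $w\in\mathbb R^{d-2}$. Put $\ell=\lfloor d/2\rfloor+1$. Let $Y$ be an arbitrary set. A real function $\rho$ on $\mathbb R^d\times Y$ is *of class $\mathcal R_n$* with constant $K$ if it is $C^n$ in $x$ and
$$
|D_x^\alpha\rho|\le K\quad(1\le|\alpha|\le n),\qquad \partial_z\rho\ge1/K .
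$$

Let $J$ be a half-open interval with $|J|\le1$. Its dyadic subintervals are obtained by repeated bisection. We write $\|h\|_I=\sup_I|h|$, and $3I$ is the concentric interval of triple length.

A family $\mathcal F$ of real functions in $C^\ell(3J)$ is called *regular* with constant $K$ if the following conditions hold for every dyadic $I\subset J$ and every difference $h$ of two members of $\mathcal F$.

- **(R1)** Each ball in $(\mathcal F,\|\cdot\|_I)$ can be covered by $K$ balls of half the radius.
- **(R2)** $|I|^k\|h^{(k)}\|_{3I}\le K\|h\|_I$ for $0\le k\le\ell$.
- **(R3)** For each $\eta>0$, the set $\{t\in J:|h(t)|\le2\eta\}$ can be covered by at most $K$ disjoint dyadic intervals, of length at least $\min\{|J|,\eta/K\}$, on which $|h|\le K\eta$.

All our upper estimates rest on the following theorem.

**Theorem 2.1.** *Let $\rho$ be of class $\mathcal R_{\ell+1}$ and let $\mathcal F$ be a regular family on $J$, both with constant $K$. Let $0<\varepsilon\le\frac12$, $w_0\in\mathbb R^{d-2}$ and $\Lambda\subset\mathbb Z$. Define $f_{y,j}$ by*
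$$
\rho\big((t,f_{y,j}(t),w_0),y\big)=j\varepsilon .
$$
*Suppose that for all $y\in Y$ and $j\in\Lambda$ there is $g_{y,j}\in\mathcal F$ such that*
$$
|J|^k\big\|(f_{y,j}-g_{y,j})^{(k)}\big\|_{3J}\le K\varepsilon,\qquad0\le k\le\ell. \tag{2.1}
$$
*Let $\psi_j$ be functions supported in $[-1,1]$ with $\|\psi_j\|_{C^\ell}\le1$, and let $c_j\in\mathbb C$. Put $\Pi=\{x:\ t\in J,\ |w-w_0|\le\varepsilon\}$. Then*
$$
\Big\|\sum_{j\in\Lambda}c_j\psi_j\Big(\frac\rho\varepsilon-j\Big)\Big\|_{\mathfrak M_4(\Pi\times Y)}\le C\Big(\log\frac1\varepsilon\Big)^{1/4}\Big(\sum_j|c_j|^2\Big)^{1/2},
$$
*where $C$ depends only on $d$ and $K$.*

We need three lemmas. The first is the test of [BS1].

**Lemma 2.2.** *If $\sigma>d/2$, then $\|\Phi\|_{\mathfrak M_p(\mathbb R^d\times Y)}\le C\sup_y\|\Phi(\cdot,y)\|_{H^\sigma(\mathbb R^d)}$ for all $p$.*

*Proof.* By Fourier inversion, $\Phi(x,y)$ is the inner product in $L^2(d\xi)$ of a function of $x$ and a function of $y$, namely of $(1+|\xi|^2)^{-\sigma/2}e^{ix\cdot\xi}$ and the conjugate of $(1+|\xi|^2)^{\sigma/2}\widehat\Phi(\xi,y)$, up to a constant. This gives the estimate for $p=\infty$. Duality and interpolation give the rest. ∎

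We denote by $A[X',Y']$ the submatrix of $A$ with rows in $X'$ and columns in $Y'$.

**Lemma 2.3.** (i) *If each entry of $A$ lies in at most $L$ of the rectangles $X_i\times Y_i$, then*
$$
\sum_i\|A[X_i,Y_i]\|_{\boldsymbol S_4}^4\le L\|A\|_{\boldsymbol S_4}^4 .
$$
(ii) *If $X$ is the disjoint union of $X_1,\dots,X_m$, then*
$$
\|\Phi\|_{\mathfrak M_4(X\times Y)}\le m^{1/4}\max_i\|\Phi\|_{\mathfrak M_4(X_i\times Y)} .
$$

*Proof.* The map $A\mapsto\{A[X_i,Y_i]\}$ has norm at most $L^{1/2}$ from $\boldsymbol S_2$ to $\ell^2(\boldsymbol S_2)$, and at most $1$ from $\boldsymbol S_\infty$ to $\ell^\infty(\boldsymbol S_\infty)$. Interpolation gives (i).

If $B_i=B[X_i,Y]$, then $B^*B=\sum B_i^*B_i$. Hence
$$
\|B\|_{\boldsymbol S_4}^2\le\sum_i\|B_i\|^2_{\boldsymbol S_4}\le m^{1/2}\Big(\sum_i\|B_i\|_{\boldsymbol S_4}^4\Big)^{1/2}.
$$
Apply this to $B=\{\Phi(x,y)A_{xy}\}$ and use (i) with $L=1$ to get (ii). ∎

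The next lemma is the main step. Let $B$ be a finite matrix. Suppose that each row $x$ carries a point $(t,z)\in J\times\mathbb R$, and each column $\nu$ carries a function $g_\nu$ from a regular family with constant $K$. Fix $\eta>0$.

For every dyadic $I\subset J$ with $|I|\ge\min\{|J|,\eta/K\}$, choose a maximal $\eta$-separated subset $\mathcal G_I$ of $\{g_\nu\}$ with respect to $\|\cdot\|_I$. For $G\in\mathcal G_I$ put
$$
X(I,G)=\{x:\ t\in I,\ |z-G(t)|\le(K+2)\eta\},
$$
$$
V(I,G)=\{\nu:\ \|g_\nu-G\|_I\le(K+1)\eta\}.
$$

**Lemma 2.4.** *Suppose that $B_{x\nu}=0$ unless $|z-g_\nu(t)|\le\eta$. Then*
$$
\|B\|_{\boldsymbol S_4}^4\le K\sum_I\sum_{G\in\mathcal G_I}\big\|B[X(I,G),V(I,G)]\big\|_{\boldsymbol S_4}^4 .
$$

*Proof.* We have
$$
\|B\|_{\boldsymbol S_4}^4=\sum_{\nu,\nu'}\Big|\sum_x\overline{B_{x\nu}}B_{x\nu'}\Big|^2 .
$$
A row contributes to the inner sum only if $|g_\nu(t)-g_{\nu'}(t)|\le2\eta$. By (R3) and the Cauchy–Schwarz inequality,
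$$
\|B\|_{\boldsymbol S_4}^4\le K\sum_I\ \sum_{\|g_\nu-g_{\nu'}\|_I\le K\eta}\ \Big|\sum_{x:\,t\in I}\overline{B_{x\nu}}B_{x\nu'}\Big|^2 .
$$
Given $I$ and such a pair $\nu,\nu'$, choose $G\in\mathcal G_I$ with $\|g_\nu-G\|_I\le\eta$. Then both $\nu$ and $\nu'$ lie in $V(I,G)$, and only rows in $X(I,G)$ contribute to the inner sum. All terms are nonnegative, so we may add the remaining pairs of columns in $V(I,G)$. This gives the result. ∎

**Proof of Theorem 2.1.** Let $A$ be a finite matrix whose rows and columns carry points of $\Pi$ and $Y$. We denote indices and the points they carry by the same letters. Only finitely many $j$ matter. Define a matrix with columns $\nu=(y,j)$ by
$$
B_{x,(y,j)}=\psi_j\big(\rho(x,y)/\varepsilon-j\big)A_{xy}.
$$
The matrix we have to estimate is $BT$, where $T_{(y,j),y'}=c_j\delta_{yy'}$. Since $\|T\|=(\sum|c_j|^2)^{1/2}$, it suffices to prove that
$$
\|B\|_{\boldsymbol S_4}^4\le C\log(1/\varepsilon)\,\|A\|_{\boldsymbol S_4}^4. \tag{2.2}
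$$

If $B_{x,(y,j)}\ne0$, then $|\rho(x,y)-j\varepsilon|\le\varepsilon$. The bounds on $\rho$ and (2.1) give $|z-g_{y,j}(t)|\le\eta$, where $\eta=C_0\varepsilon$ and $C_0\ge1$ depends only on $d$ and $K$. We apply Lemma 2.4 with this $\eta$. Conversely, the same bounds show that
$$
x\in X(I,G),\ \ (y,j)\in V(I,G)\quad\Longrightarrow\quad|\rho(x,y)-j\varepsilon|\le C\varepsilon. \tag{2.3}
$$

*The symbol on one rectangle.* Fix $I$ and $G$, and let $t_I$ be the left endpoint of $I$. Introduce coordinates $(\tau,\zeta,\omega)$ by
$$
t=t_I+|I|\tau,\qquad z=G(t)+\varepsilon\zeta,\qquad w=w_0+\varepsilon\omega .
$$
They do not depend on the column. On $X(I,G)$ we have $0\le\tau\le1$, $|\zeta|\le C$ and $|\omega|\le1$.

Let $(y,j)\in V(I,G)$ and $f=f_{y,j}$. By the implicit function theorem, the derivatives of $f$ of orders $1,\dots,\ell+1$ are bounded by a constant. Put
$$
v=\frac{z-f(t)}\varepsilon=\zeta+\frac{G(t)-f(t)}\varepsilon .
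$$
By (R2) and (2.1), $v$ and its derivatives up to order $\ell$ in the new coordinates are uniformly bounded for $-1<\tau<2$ and bounded $\zeta$. Moreover,
$$
\frac{\rho(x,y)}\varepsilon-j=\int_0^1\big(v\,\partial_z\rho+\omega\cdot\nabla_w\rho\big)\big((t,\,f(t)+\theta\varepsilon v,\,w_0+\theta\varepsilon\omega),y\big)\,d\theta .
$$
Thus $\psi_j(\rho/\varepsilon-j)$ is bounded in $C^\ell$ as a function of $(\tau,\zeta,\omega)$, for $-1<\tau<2$ and bounded $\zeta,\omega$, uniformly in the column. After multiplication by a fixed cutoff function, Lemma 2.2 shows that its norm in $\mathfrak M_4(X(I,G)\times V(I,G))$ is at most $C$.

Let $Y(I,G)$ be the set of $y$ such that $(y,j)\in V(I,G)$ for some $j$. If $X(I,G)$ is nonempty, then by (2.3) each $y$ occurs with at most $C$ values of $j$. Repeating each column of a matrix at most $C$ times increases its norm by a factor of at most $C^{1/2}$. Therefore
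$$
\big\|B[X(I,G),V(I,G)]\big\|_{\boldsymbol S_4}\le C\big\|A[X(I,G),Y(I,G)]\big\|_{\boldsymbol S_4}. \tag{2.4}
$$

*The overlap of the rectangles.* Fix $(x,y)$, and let us count the pairs $(I,G)$ for which $(x,y)\in X(I,G)\times Y(I,G)$. There are at most $C\log(1/\varepsilon)$ possible intervals $I$, since each contains $t$. By (2.3), there are at most $C$ possible values of $j$. Given $I$ and $j$, condition (R1) leaves at most $C$ functions $G\in\mathcal G_I$ within distance $(K+1)\eta$ of $g_{y,j}$.

The overlap is therefore at most $C\log(1/\varepsilon)$. Now (2.2) follows from Lemma 2.4, inequality (2.4) and Lemma 2.3(i). ∎

## 3. Estimates of composite symbols

In this section we estimate $F\circ\rho$ for Sobolev functions $F$. Let $U\subset\mathbb R^d$ be open, let $X\subset U$ be compact, and let $Y$ be an arbitrary set. We consider real functions $\rho$ on $U\times Y$ with
$$
\inf|\nabla_x\rho|>0 .
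$$
The following results are analogs of the theorem of [CGT] on radial multipliers.

**Theorem 3.1.** *Suppose that $\rho$ is $C^\infty$ in $x$ and that each derivative $D_x^\alpha\rho$, $|\alpha|\ge1$, is bounded on $U\times Y$. If $1\le p\le\infty$ and $s>\frac12+\delta_d(p)$, then*
$$
\|F\circ\rho\|_{\mathfrak M_p(X\times Y)}\le C\|F\|_{H^s(\mathbb R)},\qquad F\in H^s(\mathbb R). \tag{3.1}
$$

**Theorem 3.2.** *Let $d=2$ and $n\ge3$. Suppose only that $\rho$ is $C^n$ in $x$, with bounded derivatives of orders $1,\dots,n$. Then (3.1) holds for $4/3\le p\le4$ and $s>\frac12+\frac an$.*

We are going to replace the level curves of $\rho$ by their Taylor polynomials.

**Lemma 3.3.** *The real polynomials $P$ of degree less than $n$ with $\|P'\|_J\le K_0$ form a regular family on $J$. Its constant depends only on $n$, $\ell$ and $K_0$.*

*Proof.* Conditions (R1) and (R2) follow by rescaling $I$ to the unit interval, since the space of polynomials has dimension $n$. In particular, $\|h\|_{3I}\le\kappa\|h\|_I$ with $\kappa=\kappa(n)\ge1$.

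To check (R3), call a dyadic interval $I$ *good* if $\|h\|_I\le4\kappa\eta$. Let $S=\{t\in J:|h(t)|\le2\eta\}$. Since $|h'|\le2K_0$, every point of $S$ lies in a good interval of length at least $\min\{|J|,\eta/(2K_0)\}$. The maximal good intervals that meet $S$ are disjoint and cover $S$.

Let $I\ne J$ be one of them. Its parent is not good and lies in $3I$, so $\|h\|_I>4\eta$. As $I$ meets $S$, the polynomial $h$ is nonconstant and $|h|=3\eta$ at some point of $I$. There are fewer than $2n$ such points, and hence fewer than $2n$ such intervals. ∎

**Proof of Theorems 3.1 and 3.2.** Fix $n\ge\ell+1$. In Theorem 3.1 we may take $n$ as large as we please.

We first localize. Given $x_0\in X$, split $Y$ into at most $2d$ classes so that on each class one of the derivatives $\pm\partial_i\rho(x_0,y)$ is bounded below by a positive constant. After a permutation and a reflection of the coordinates, it is $\partial_z\rho$.

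Let $L_y$ be the affine Taylor polynomial of $\rho(\cdot,y)$ at $x_0$. Let $\theta$ be a smooth cutoff function equal to $1$ near the origin. For small $r$, the function
$$
L_y(x)+\theta\Big(\frac{x-x_0}r\Big)\big(\rho(x,y)-L_y(x)\big)
$$
is of class $\mathcal R_n$ and agrees with $\rho$ for $x$ near $x_0$. By compactness, we may assume that $\rho$ is of class $\mathcal R_n$ and that $X$ is a unit cube.

Let $F=\sum_{k\ge0}F_k$ be a Littlewood–Paley decomposition, with $\widehat{F_k}$ supported in $[-2^{k+1},2^{k+1}]$. We claim that
$$
\|F_k\circ\rho\|_{\mathfrak M_p(X\times Y)}\le C2^{k\sigma}\|F_k\|_{L^2} \tag{3.2}
$$
in each of the following cases:
$$
p=2,\ \ \sigma=\frac12;\qquad\quad p=4,\ \ \sigma>\frac d4+\frac1{4n};\qquad\quad p=\infty,\ \ \sigma>\frac d2 .
$$

For $p=2$ this is Bernstein's inequality.

For $p=\infty$, take $\chi\in C_c^\infty(\mathbb R^d)$ equal to $1$ on $X$. The chain rule, the substitution $z\mapsto\rho$ and Bernstein's inequality give
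$$
\|\chi\cdot F_k(\rho(\cdot,y))\|_{H^\sigma}\le C2^{k\sigma}\|F_k\|_{L^2}
$$
for $\sigma=0$ and $\sigma=\ell$, and hence for all intermediate $\sigma$. It remains to apply Lemma 2.2.

For $p=4$, put $\varepsilon=2^{-k-1}$. A smooth partition of unity gives
$$
F_k(u)=\sum_{j\in\mathbb Z}c_j\psi_j(u/\varepsilon-j),
$$
with $\psi_j$ as in Theorem 2.1. By the Sobolev embedding on intervals of length $2$ and Bernstein's inequality, the coefficients can be chosen so that
$$
\sum_j|c_j|^2\le C\|F_k(\varepsilon\,\cdot)\|_{H^{\ell+1}}^2\le C\varepsilon^{-1}\|F_k\|_{L^2}^2 .
$$

Split $X$ into $m\le C\varepsilon^{-(d-2)-1/n}$ parts, each contained in a set $\Pi$ as in Theorem 2.1 with $|J|=\varepsilon^{1/n}$. The derivatives of $f_{y,j}$ of orders $1,\dots,n$ are uniformly bounded. Let $g_{y,j}$ be the Taylor polynomial of $f_{y,j}$ of degree $n-1$ at an endpoint of $J$. Then (2.1) holds, and by Lemma 3.3 these polynomials belong to a regular family with a uniform constant.

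Theorem 2.1 and Lemma 2.3(ii) now give
$$
\|F_k\circ\rho\|_{\mathfrak M_4}\le Cm^{1/4}(k+1)^{1/4}\,2^{k/2}\|F_k\|_{L^2}\le C(k+1)^{1/4}\,2^{k(d+1/n)/4}\|F_k\|_{L^2}.
$$
This proves the claim.

By interpolation and duality, (3.2) holds for $a\le\frac14$ whenever $\sigma>\frac12+(d-2)a+\frac an$. For $a\ge\frac14$ it holds whenever $\sigma>da+\frac1{4n}$. Under the hypotheses of either theorem we can thus choose $\sigma<s$. Since $\|F_k\|_{L^2}\le C2^{-ks}\|F\|_{H^s}$, summation over $k$ completes the proof. ∎

## 4. Bochner–Riesz means

In this section we return to the symbols $\rho_+^\delta$.

**Proof of Theorem 1.1.** By compactness, it suffices to work in a product of small coordinate neighborhoods of a point $(x_0,y_0)$. If $\rho(x_0,y_0)\ne0$, the symbol is smooth there and Lemma 2.2 applies.

Otherwise $\nabla_x\rho\ne0$ or $\nabla_y\rho\ne0$ at this point. By transposition we may assume the former. Take $\chi\in C_c^\infty(\mathbb R)$ equal to $1$ on the local range of $\rho$. The function $F(u)=\chi(u)u_+^\delta$ belongs to $H^s$ for all $s<\delta+\frac12$, and Theorem 3.1 gives the result. ∎

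The same argument with Theorem 3.2 shows that, for $d=2$, $n\ge3$ and $4/3\le p\le4$, the conclusion holds for $\rho\in C^n$ provided that $\delta>a/n$.

Curvature allows us to say more. Recall that $\{\rho=0\}$ has *nonzero rotational curvature* at a point if
$$
\det\begin{pmatrix}0&\nabla_y\rho\\ \nabla_x\rho&\nabla_x\nabla_y\rho\end{pmatrix}\ne0
$$
at that point. This condition depends neither on the defining function nor on the coordinates in $M$ and $N$. The next theorem extends the estimate of [Co].

**Theorem 4.1.** *Let $d=2$ and $\rho\in C^3(M\times N)$. Suppose that $\{\rho=0\}$ has nonzero rotational curvature at every point. Let $\psi\in C^2(\mathbb R)$ be supported in $[-1,1]$. Then, for compact sets $X\subset M$ and $Y\subset N$, for $4/3\le p\le4$ and for all small $\varepsilon>0$,*
$$
\|\psi(\rho/\varepsilon)\|_{\mathfrak M_p(X\times Y)}\le C\Big(\log\frac1\varepsilon\Big)^{a}.
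$$

*Proof.* It suffices to take $p=4$ and to work near a zero of $\rho$. There $\nabla_x\rho\ne0$. As in §3, we may assume that $\rho$ is of class $\mathcal R_3$. Write its zero set as $z=f(t,y)$.

The curvature condition says that $y\mapsto(f(t,y),\partial_tf(t,y))$ has nonzero Jacobian. Let $y,y'$ lie in a small neighborhood, and put $h=f(\cdot,y)-f(\cdot,y')$ and $r=|y-y'|$. For a short interval $J$ we have
$$
|h|+|h'|\ge c_1r,\qquad|h|+|h'|+|h''|\le C_1r\qquad\text{on }3J .
$$
Shrink $J$ so that $C_1|J|\le c_1/4$. Then either $|h|\ge c_1r/2$ throughout $J$, or $|h'|\ge c_1r/4$ throughout $J$. In both cases, for every dyadic $I\subset J$,
$$
\|h\|_I\asymp|h(t_I)|+|I|r\asymp|h(t_I)|+|I|\,|h'(t_I)| .
$$
The first equivalence gives (R2). The second shows that the family $\{f(\cdot,y)\}$ with the metric $\|\cdot\|_I$ is bi-Lipschitz equivalent to a subset of the plane, which gives (R1).

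To check (R3), let $S=\{t\in J:|h(t)|\le2\eta\}$. If $r\le4\eta/c_1$, the interval $J$ itself will do. If $r>4\eta/c_1$ and $S$ is nonempty, the second alternative holds, so $S$ has diameter at most $16\eta/(c_1r)$. Cover $S$ by one or two dyadic intervals of the least length that is at least $\min\{|J|,16\eta/(c_1r)\}$, each meeting $S$. On these intervals $|h|\le C\eta$. Since $r$ is bounded, they are long enough for (R3).

Thus the family is regular. Apply Theorem 2.1 with $\Lambda=\{0\}$ and $g_{y,0}=f(\cdot,y)$. ∎

The power of the logarithm cannot be lowered even for the disc. This is a consequence of the Besicovitch construction, see [dS].

**Corollary 4.2.** *Let $\rho\in C^\infty(\mathbb R^d)$ be real. Suppose that $\{\rho\ge0\}$ is compact and $\nabla\rho\ne0$ on $\{\rho=0\}$. If $1<p<\infty$ and $\delta>\delta_d(p)$, then $\rho_+^\delta$ is a completely bounded Fourier multiplier of $L^p(\mathbb R^d)$.*

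*Proof.* Let $Q_k$, $k\in\mathbb Z^d$, be the unit lattice cubes. The symbol $\rho(x-y)_+^\delta$ is supported on finitely many sets of the form $\bigcup_kQ_k\times Q_{k+m}$. On each of these it is block diagonal, and the blocks are translates of one another. Its norm there equals the norm of one block, which is finite by Theorem 1.1.

It remains to use the equality of the completely bounded norms of a Fourier multiplier and of the corresponding Toeplitz Schur multiplier on an amenable group [CdS]. ∎

For $d=2$ this contains the boundedness theorem of [L] for the disc, and the operator-valued form of the result of [Sj] for the boundary of any smooth bounded domain.

## 5. Sharpness of the exponents

In this section we show that the conditions on $\delta$ cannot be improved.

**Theorem 5.1.** *Let $\rho$ be as in Theorem 1.1, and suppose that $\{\rho=0\}$ has nonzero rotational curvature at $(x_0,y_0)$. Let $\delta>0$. If $\rho_+^\delta\in\mathfrak M_p$ on a product neighborhood of $(x_0,y_0)$, then $\delta>da-\frac12$.*

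*Proof.* Put $q=\min\{p,p'\}$, so that $1/q=\frac12+a$. Let $\chi_1$ and $\chi_2$ be smooth cutoff functions with small supports, equal to $1$ near $x_0$ and $y_0$. Apply the multiplier to the rank one kernel $\chi_1(x)\chi_2(y)$. We find that the operator $T$ with kernel $\chi_1(x)\rho(x,y)_+^\delta\chi_2(y)$ belongs to $\boldsymbol S_q$.

The Fourier transform of $u_+^\delta$ is a nonzero multiple of $(\theta-i0)^{-\delta-1}$. Hence $T$ is a classical Fourier integral operator with phase $\theta\rho(x,y)$, of order $-\mu$, where $\mu=\delta+\frac{d+1}2$. By the curvature assumption, its canonical relation is a canonical graph if the supports are small. It follows that $T^*T$ is a classical pseudodifferential operator of order $-2\mu$ whose principal symbol is not identically zero [Hö, §25.3].

By the Weyl formula for operators of negative order [BS2], the singular values of $T$ satisfy $s_k(T)\sim ck^{-\mu/d}$ with $c>0$. Thus $q\mu>d$, which is the required inequality. ∎

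Suppose that $d=2$ or $a\ge1/4$, and that the rotational curvature is nonzero somewhere. Theorems 1.1 and 5.1 then give the exact range of positive $\delta$. In the same cases the threshold for $s$ in Theorem 3.1 cannot be lowered. This follows from Theorem 5.1 if $\delta_d(p)>0$, and from the failure of the embedding $H^{1/2}\subset L^\infty$ if $\delta_d(p)=0$.

Without curvature, the loss in Theorem 3.2 really occurs.

**Theorem 5.2.** *For every $n\ge1$ there is $g\in C^n(\mathbb R^2)$ with the following property. If $\rho(x,y)=x_2-y_2+g(x_1,y_1)$ and $0<\delta<a/n$, then $\rho_+^\delta\notin\mathfrak M_p([0,2]^2\times[0,2]^2)$.*

*Proof.* We may assume that $p\ge2$. Choose disjoint intervals $J_k\subset[0,2]$ of lengths $k^{-2}$, $k\ge1$. Divide $J_k$ into $2^k$ intervals of length $h_k=2^{-k}k^{-2}$, with midpoints $t_{k,i}$.

Let $H^{(k)}$ be a Hadamard matrix of order $2^k$. Take $\varphi\in C_c^\infty(-\frac12,\frac12)$ with $\varphi(0)=1$, and put
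$$
g(t,u)=\sum_{k\ge1}\frac{h_k^n}k\sum_{i,j}H^{(k)}_{ij}\,\varphi\Big(\frac{t-t_{k,i}}{h_k}\Big)\varphi\Big(\frac{u-t_{k,j}}{h_k}\Big).
$$
The summands have disjoint supports, and the $k$th block has $C^n$ norm $O(1/k)$. So $g\in C^n$.

At the points $x=(t_{k,i},0)$ and $y=(t_{k,j},0)$, the symbol equals
$$
\Big(\frac{h_k^n}k\Big)^\delta\,\frac{1+H^{(k)}_{ij}}2 .
$$
Entrywise multiplication by $H^{(k)}$ takes $H^{(k)}$, whose norm is $2^{k/2+k/p}$, to the matrix of ones, whose norm is $2^k$. Hence $\|H^{(k)}\|_{\mathfrak M_p}\ge2^{ka}$, and
$$
\|\rho_+^\delta\|_{\mathfrak M_p}\ge\tfrac12\,2^{-kn\delta}k^{-(2n+1)\delta}\,(2^{ka}-1).
$$
The right-hand side is unbounded in $k$ when $\delta<a/n$. ∎

Thus, for $C^n$ domains in the product of two surfaces, $n\ge3$, the critical order for $4/3\le p\le4$ is exactly $a/n$. We have not decided the case $\delta=a/n$.

For $d\ge3$ and $0<a<1/4$, one expects the threshold $\max\{da-\frac12,0\}$, and our method does not give it. By Corollary 4.2 and its proof, such a result would contain the Bochner–Riesz conjecture. We mention that a proof of that conjecture for scalar functions on $\mathbb R^3$ appears in the preprint [O].
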